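\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{algo}[theorem]{Algorithm}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\score}{score}
\DeclareMathOperator{\id}{id}

\begin{document}
\title{Convex programs match correlated random graphs robustly}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Two correlated Erd\H{o}s--R\'enyi graphs can be matched in polynomial time whenever their correlation $\rho$ is a positive constant and their average degree is $n^{\Omega(1)}$. We show that this remains true when an adversary inserts and deletes a constant fraction $\eps$ of the edges. Our algorithm mismatches $O(\eps n/\rho)$ vertices, which is optimal up to a constant factor. For dense graphs and Gaussian matrices it tolerates $\eps=\Omega(\rho)$, which is also optimal. The best previous polynomial-time guarantee known to us required dense inputs and corruptions confined to a principal minor on $o(n/\log^{20}n)$ vertices. We replace each graph by a proxy that has the local statistics of a clean sample, as Ivkov and Schramm did for approximate message passing.
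\end{abstract}

\section{Introduction}

Graph matching asks for the bijection between the vertices of two graphs that lines up the most edges. It is NP-hard in the worst case. The standard average-case version, proposed in \cite{PG11} as a model of network de-anonymization, draws two Erd\H{o}s--R\'enyi graphs whose edges have correlation $\rho$ and hides the correspondence between their vertices. Its information-theoretic limits are well understood \cite{CK16,WXY22}, and a long line of work has produced efficient algorithms \cite{BCLSS19,DMWX21,FMWX23,MRT23,MWXY23}.

Most of these algorithms give each vertex a \emph{signature}, such as a vector of rooted subgraph counts, and then pair up vertices with similar signatures. When $\rho$ is a small constant, each coordinate of a signature carries very little information, so many coordinates must be combined. Ding and Li \cite{DL22,DL23} showed that this can be done in polynomial time for every constant $\rho>0$, provided that the average degree is $n^{\Omega(1)}$.

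These analyses add up many weak signals, and they rely on the independence of the edges to cancel the noise. They say little once an adversary has edited one percent of the edges. The only robust polynomial-time algorithm we know of at small constant correlation is due to Li \cite{Li25}. It handles Gaussian matrices in which a principal minor on $o(n/\log^{20}n)$ vertices is corrupted. This leaves a basic problem open.
\begin{center}
\emph{Can correlated random graphs be matched in polynomial time\\ when a constant fraction of their edges is adversarial?}
\end{center}

Ivkov and Schramm \cite{IS24} found a general way to protect an iterative algorithm. They search for a \emph{proxy} matrix that mostly agrees with the corrupted input and has the \emph{local statistics} of a clean sample, meaning the same counts of small weighted subgraphs. They then prove that approximate message passing (AMP) behaves on the proxy as it does on the clean input. This simulation loses accuracy quickly with the number of iterations. It also needs the corruptions to lie in a principal minor, and they show that simulation is impossible for arbitrary entrywise corruptions. The matching algorithms above need a number of iterations that grows with $n$, so we face a second question.
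\begin{center}
\emph{Can local statistics protect an iteration that is too long to simulate?}
\end{center}

We answer both questions affirmatively. We keep the proxy and its local statistics, but we do not ask it to reproduce the clean computation. Instead we design an iteration that succeeds on \emph{every} feasible proxy near the input.

\subsection{Our results}

We first fix the model. Throughout, $q\le 1/2$ is the edge density and $d=nq(1-q)$, which is within a factor of two of the average degree.

\begin{definition}[Correlated random graphs]
Let $\pi^*$ be a permutation of $[n]$. Independently for each pair $\{i,k\}$, draw two $\mathrm{Bernoulli}(q)$ variables with correlation $\rho$. The first says whether $\{i,k\}$ is an edge of the first graph. The second says whether $\{\pi^*(i),\pi^*(k)\}$ is an edge of the second graph.
\end{definition}

\begin{definition}[$\eps$-corruption]
An \emph{$\eps$-corruption} of a pair of graphs is any pair obtained from it by at most $\eps dn/2$ edge insertions and deletions in total.
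\end{definition}

Each graph has about $qn^2/2$ edges, so the adversary controls a $\Theta(\eps)$ fraction of them. It may look at both graphs and at $\pi^*$.

\begin{theorem}[Main theorem]\label{thm:main}
Fix $\delta\in(0,1)$ and $\rho\in(0,1]$. There are a constant $\eps_0>0$ and a deterministic polynomial-time algorithm with the following property. Let $n^{\delta-1}\le q\le 1/2$. With probability $1-o(1)$ over the correlated graphs, for every $\eps\le\eps_0$ and every $\eps$-corruption, the algorithm, given $q$ and the corrupted graphs, returns a permutation $\hat\pi$ such that:
\begin{enumerate}
\item $\hat\pi$ differs from $\pi^*$ on at most $9\eps n/\rho$ vertices;
\item $\hat\pi=\pi^*$ if no vertex of either graph meets more than $\rho d/32$ of the changes.
\end{enumerate}
If $q$ is a fixed constant, one may take $\eps_0=\rho/20000$, with the running time also depending on $q$.
\end{theorem}

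Every algorithm can be forced to mismatch about $\eps n/(5\rho)$ vertices, and nothing can be recovered once $\eps\ge5\rho$ (Observation~\ref{obs:lower}). So the error is optimal up to a constant factor, and for constant $q$ so is the amount of corruption tolerated.

In the Gaussian model, the two edge indicators are replaced by standard Gaussians with correlation $\rho$.

\begin{corollary}[Robust matching of Gaussian matrices]\label{cor:gauss}
Fix $\rho\in(0,1]$. There is a polynomial-time algorithm for the Gaussian model with the following guarantees, which hold with probability $1-o(1)$. If at most $\eps n^2$ entries are changed symmetrically, where $\eps\le\rho/160000$, it mismatches at most $72\eps n/\rho$ vertices. If a principal minor on at most $\rho n/600$ vertices is changed in each matrix, it returns $\pi^*$ exactly.
\end{corollary}

\begin{remark}
As in \cite{DL22,DL23,Li25}, the exponent of the running time grows as $\rho\to0$. Ours is far too large for practical use, and we have not optimized any constant. Low-degree lower bounds for detection suggest that some dependence on $\rho$ is necessary \cite{DDL23}.
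\end{remark}

\subsection{Relationship to prior work}

\paragraph{Matching without corruptions.}
Counting trees gives polynomial-time algorithms, even at logarithmic degree, when $\rho^2$ exceeds Otter's constant $\alpha\approx0.338$ \cite{MWXY23}. For smaller $\rho$ and degree $n^{o(1)}$ there is evidence of hardness \cite{DDL23}. The case $\eps=0$ of Theorem~\ref{thm:main} is the result of Ding and Li \cite{DL23}. We take from them the idea of guessing a constant number of matched \emph{seed} vertices. They then iterate a nonlinear map on features of growing dimension, whereas our iteration is linear. It is a reweighted form of the tensor-product operator of \cite{FQR20}, and our scores are inner products of subgraph counts, in the spirit of \cite{BCLSS19,MWXY23}.

\paragraph{Matching with corruptions.}
Ameen and Hajek \cite{AH24} studied the statistical limits of matching with corrupted vertices. For dense graphs, the additive approximation scheme of Arora, Frieze and Kaplan \cite{AFK02} copes with a constant fraction of corruptions, but takes time $n^{O(\log n)}$. Li \cite{Li25} combined the Ding--Li iteration with the spectral cleaning of \cite{IS25}. Theorem~\ref{thm:main} improves on Li's result in three ways: the corrupted fraction is constant, the corruptions may lie anywhere, and the graphs may be polynomially sparse.

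\paragraph{Local statistics.}
Constraining a semidefinite program by local statistics goes back to Banks, Mohanty and Raghavendra \cite{BMR21}. The use of such constraints on a proxy matrix to protect an iterative algorithm is from \cite{IS24}, and it is the starting point of this paper. For robust community detection, see \cite{HHMRS26} and its references. Our Lemma~\ref{lem:norm} is a Schatten-norm form of the Cauchy--Schwarz inequality behind Pisier's operator Hilbert space \cite{Pis96}, and Lemma~\ref{lem:moment} resembles the moment bounds for quantum expanders \cite{Has07}. The rounding uses standard tools: a semidefinite relaxation of quadratic assignment \cite{ZKRW98}, Grothendieck's inequality as in \cite{GV16}, and projected power iteration \cite{OV17}.

\subsection{Discussion and open problems}

For sparse graphs our $\eps_0$ is $(c\rho)^{O(1/\delta)}$ for an absolute constant $c$, and we do not know whether $\Omega(\rho)$ is possible in polynomial time. Our results also do not cover degree $n^{o(1)}$. Can the tree-counting algorithms for $\rho^2>\alpha$ be made robust in that range? Finally, it would be interesting to remove the search over seeds when $\rho$ is close to $1$.

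\subsubsection{Limits of robustness for graph matching}

\begin{observation}[The error cannot be improved]\label{obs:lower}
Fix $\eps>0$ and let $\pi^*$ be uniformly random. There is an adversary producing $\eps$-corruptions against which every estimator, with probability $1-o(1)$, mismatches at least $\min\{1,\eps/(5\rho)\}n-o(n)$ vertices.
\end{observation}
\begin{proof}
The joint law of two corresponding edge indicators is at total variation distance $2\rho d/n$ from the product of its marginals. So the first indicator can be resampled to be $\mathrm{Bernoulli}(q)$ and independent of the second, while changing with probability $2\rho d/n$. Do this for all pairs meeting a fixed set $R$ of $m=\min\{n,\lfloor\eps n/(5\rho)\rfloor\}$ vertices. The expected number of changes is at most $2\rho dm\le0.4\eps dn$. By the Chernoff bound the budget is exceeded with probability $o(1)$, and in that case the adversary does nothing.

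Given the resampled graphs and the values of $\pi^*$ outside $R$, the restriction of $\pi^*$ to $R$ is a uniformly random bijection. Hence any estimator matches at most one vertex of $R$ in expectation. Markov's inequality finishes the proof.
\end{proof}

The same argument applies to the Gaussian model, where the total variation distance is $O(\rho)$.

\paragraph{Organization.}
Section~\ref{sec:overview} explains the ideas, and Section~\ref{sec:prelims} defines the local statistics. Section~\ref{sec:main} gives the algorithm and proves Theorem~\ref{thm:main}. The probabilistic estimates are in Appendices~\ref{app:conc} and~\ref{app:features}.

\section{Proof overview}\label{sec:overview}

Suppose for now that $q=1/2$ and that $\pi^*$ is the identity. Let $A$ and $B$ be the centered adjacency matrices.

\paragraph{A linear iteration on pairs.}
Guess $K$ correctly matched seeds, where $K$ is a large constant. Let $G,H\in\R^{n\times K}$ be the corresponding columns of $A$ and $B$, and put $W=GH^\top/K$. The entries $W_{ii}$ are of order $\rho$, while a typical $W_{ij}$ is of order $K^{-1/2}$. Consider the symmetric operator
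\[
\cL(X)=\tfrac1d\,W\circ\big(A(W\circ X)B\big)
\]
on $n\times n$ matrices, where $\circ$ is the entrywise product. The identity matrix has Rayleigh quotient $\lambda$ of order $\rho^3$. On the other hand, the bulk of the $n^2$ eigenvalues has size $O(K^{-1/2})$, and $\tr\cL^p\le9^p$ for an even $p\approx4\log n/\log K$.

We give the pair $(i,j)$ a score equal to the corresponding diagonal entry of $\cL^p$. By Jensen's inequality the true pairs have total score at least $\lambda^p$. All pairs together have total score at most $9^p$. For large $K$ the ratio $(9/\lambda)^p$ is a tiny power of $n$, so thresholding the scores leaves only a few candidates per vertex.

\paragraph{The signal survives corruption.}
Jensen's inequality reduces $p$ steps of the iteration to the Rayleigh quotient of a single step. That quotient is essentially a count of common edges, and it barely moves when a small fraction of the entries is changed. So the adversary cannot cancel the signal, even though $\lambda^p$ is far smaller than $\eps$. It can, however, bury the signal by creating large eigenvalues.

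\paragraph{Local statistics control the noise.}
The quantity $\tr\cL^p$ is an inner product between a vector of cycle statistics of $A$ and the same vector for $B$. It therefore suffices to bound the length of each vector separately. Such a bound involves only one graph, so we can enforce it without knowing $\pi^*$. Although it has degree $2p=\Theta(\log n)$ in the matrix, it defines a \emph{convex} set. We replace each corrupted matrix by a nearest point of this set. This restores the trace bound and keeps the signal.

\paragraph{From a short list to a matching.}
We solve a semidefinite relaxation of graph matching restricted to the candidate pairs. With so few candidates, a union bound over all lists and Grothendieck's inequality show that its solution is close to the truth. A local improvement step then gives the optimal error.

\paragraph{Sparse graphs.}
When $d=n^\delta$, a seed has too few neighbors to be useful directly. We instead build $G$ and $H$ from walks of length about $1/\delta$ out of the seeds. These are polynomials of constant degree, so they can be simulated in the manner of \cite{IS24,IS25}.

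\section{Preliminaries}\label{sec:prelims}

\subsection{Notation}
We write $\|\cdot\|$, $\|\cdot\|_F$ and $\|\cdot\|_1$ for the operator, Frobenius and entrywise $\ell_1$ norms. The letter $C$ denotes an absolute constant that may change between occurrences. Asymptotic notation refers to $n\to\infty$ with $\delta,\rho,K$ fixed, and is uniform over corruptions. Note that $d\ge n^\delta/2$.

Our analysis holds for any way of breaking ties, so we relabel the second graph and assume $\pi^*=\id$. The centered adjacency matrices $A,B$ have zero diagonal, and their other entries equal the edge indicator minus $q$. Thus their entries lie in $[-1,1]$, and for $i\ne k$,
\begin{equation}\label{eq:moments}
\E A_{ik}B_{ik}=\rho d/n,\qquad \E\big|A_{ik}^aB_{ik}^b\big|\le d/n\quad\text{whenever }a+b\ge2 .
\end{equation}
The corrupted graphs give matrices $A',B'$ in the same way. Let $e_i$ be the number of changed entries in row $i$ of $A$ plus the number in row $i$ of $B$. Then
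\[
\textstyle\sum_ie_i=\|A-A'\|_1+\|B-B'\|_1\le\eps dn .
\]
For permutations $\sigma,\tau$, let $f^\sigma$ be the indicator vector of the fixed points of $\sigma$, and put
\[
S(\tau,\sigma)=\sum_{i,k}A_{ik}B_{\tau(i)\sigma(k)},\qquad S'(\tau,\sigma)=\sum_{i,k}A'_{ik}B'_{\tau(i)\sigma(k)} .
\]

\subsection{Cycle statistics}
Fix an integer $K\ge2$, and let $p$ be the least even integer with $p\ge4\log n/\log K$. Then $n^2K^{-p/2}\le1$.

\begin{definition}[Mask]
A \emph{mask} is a matrix $G\in\R^{n\times K}$ whose entries are multiples of $1/n$, whose rows have length at most $\sqrt K$, and which satisfies $\|G\|\le\sqrt n$.
\end{definition}

For large $n$ there are at most $e^{2Kn\log n}$ masks. If $G,H$ are masks and $W=GH^\top/K$, then
\begin{equation}\label{eq:W}
|W_{ij}|\le1,\qquad \textstyle\sum_iW_{ij}^2\le n/K,\qquad\sum_jW_{ij}^2\le n/K .
\end{equation}

\begin{definition}[Pair operator and cycle statistics]
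For masks $G,H$ and symmetric matrices $Y,Z$, let $\cL_{G,H}(Y,Z)$ be the symmetric $n^2\times n^2$ matrix with entries
\[
\cL_{G,H}(Y,Z)_{(i,j),(k,l)}=\tfrac1d\,W_{ij}Y_{ik}Z_{jl}W_{kl},\qquad W=GH^\top/K .
\]
For a word $w=(a_1,b_1,\dots,a_p,b_p)\in[K]^{2p}$, with $i_{p+1}=i_1$, define
\[
t_w(Y,G)=d^{-p/2}\sum_{i_1,\dots,i_p}\prod_{r=1}^pG_{i_ra_r}G_{i_rb_r}Y_{i_ri_{r+1}},\qquad
\nu_G(Y)=\big(\E_w\,t_w(Y,G)^2\big)^{1/(2p)},
\]
where $w$ is uniformly random.
\end{definition}

When $G$ consists of columns of $Y$, the statistic $t_w$ counts closed walks in which every vertex is also joined to two prescribed seeds.

\begin{lemma}[Cycle statistics define a seminorm]\label{lem:norm}
For all masks $G,H$ and symmetric $Y,Z$,
\[
\tr\cL_{G,H}(Y,Z)^p=\E_w\big[t_w(Y,G)\,t_w(Z,H)\big]\le\big(\nu_G(Y)\,\nu_H(Z)\big)^p .
\]
Moreover, $\nu_G$ is a seminorm, $\nu_G^{2p}$ can be evaluated in polynomial time, and $\nu_G(Y)\le\|Y\|_F/\sqrt d$.
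\end{lemma}
\begin{proof}
Expanding the trace gives
\begin{equation}\label{eq:trace}
\tr\cL_{G,H}(Y,Z)^p=d^{-p}\sum_{i_1,\dots,i_p}\ \sum_{j_1,\dots,j_p}\ \prod_{r=1}^pW_{i_rj_r}^2\,Y_{i_ri_{r+1}}Z_{j_rj_{r+1}} .
\end{equation}
Substituting $W_{ij}^2=\E_{a,b\in[K]}\,G_{ia}G_{ib}H_{ja}H_{jb}$ gives the identity. The inequality is Cauchy--Schwarz.

Since $p$ is even, the Schatten $p$-norm of $\cL_{G,G}(Y,Z)$ is therefore at most $\nu_G(Y)\nu_G(Z)$, with equality when $Y=Z$. The map $\cL_{G,G}$ is bilinear, so the triangle inequality for the Schatten norm gives
\[
\nu_G(Y+Z)^2\le\nu_G(Y)^2+2\nu_G(Y)\nu_G(Z)+\nu_G(Z)^2 .
\]
Homogeneity is clear. The value $\nu_G(Y)^{2p}$ is the trace of a power of an $n^2\times n^2$ matrix. The last claim holds because the Schatten $p$-norm is at most the Frobenius norm and $|W_{ij}|\le1$.
\end{proof}

\subsection{Standard facts}

\begin{fact}[Grothendieck's inequality; see \cite{GV16}]\label{fact:groth}
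If $M\succeq0$ has diagonal entries at most $1$, then $|\langle N,M\rangle|\le2\max_{x,y}x^\top Ny$ for every $N$, where $x,y$ range over sign vectors.
\end{fact}

\begin{fact}[\cite{Vu07}]\label{fact:op}
With probability $1-o(1)$, both $\|A\|$ and $\|B\|$ are at most $3\sqrt d$.
\end{fact}

\begin{fact}[\cite{FK81}; see {\cite[Lemma 2.1.23]{AGZ10}}]\label{fact:FK}
Up to relabeling the vertices, there are at most $2^\ell\ell^{3(\ell-2v+2)}$ closed walks of length $\ell$ that visit exactly $v$ vertices and use each of their edges at least twice. There are none if $v>\ell/2+1$.
\end{fact}

\begin{fact}[Blowing up]\label{fact:blow}
Let $\cS$ be a set of pairs with $\Pr[(A,B)\in\cS]\ge1/2$, and let $t\ge1$. With probability at least $1-e^{-t}$, some $(\tilde A,\tilde B)\in\cS$ satisfies $\|A-\tilde A\|_1+\|B-\tilde B\|_1\le C(\sqrt{dnt}+t)$.
\end{fact}
\begin{proof}
The distance to $\cS$ changes by at most $4$ when one of the independent variables $(A_{ik},B_{ik})$ changes. Each of these variables equals $(-q,-q)$ with probability at least $1-2q$. So the Doob martingale of the distance has increments at most $4$ and total conditional variance at most $32dn$. Apply Freedman's inequality \cite{Fre75} to both tails. The lower tail shows that the mean distance is at most $C\sqrt{dn}$, and the upper tail gives the claim.
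\end{proof}

\section{Robust matching with local statistics}\label{sec:main}

\subsection{Description of the algorithm}

The masks come from a matrix of features, computed separately for each graph. We prove the following in Appendix~\ref{app:features}.

\begin{lemma}[Robust features]\label{lem:features}
There are constants $\kappa\in(0,1)$, $\eps_0\in(0,\rho/20000]$ and $K_0$, and a polynomial-time map $A'\mapsto\Phi(A')\in\R^{n\times n}$ with $\|\Phi(A')\|\le\sqrt n/20$, such that the following holds for each fixed $K\ge K_0$. With probability $1-o(1)$, every $\eps_0$-corruption satisfies
\begin{equation}\label{eq:features}
\E_{s}\ \frac1n\sum_i\Big|\frac1K\sum_{a=1}^K\Phi(A')_{is_a}\Phi(B')_{is_a}-2\kappa\Big|\le\frac{\kappa}{1000},
\end{equation}
where $s$ is uniform in $[n]^K$. If $q$ is fixed, we may take $\eps_0=\rho/20000$, with $\kappa$ and $K_0$ depending on $q$.
\end{lemma}

Given $s\in[n]^K$, form $G(A',s)$ as follows. Take columns $s_1,\dots,s_K$ of $\Phi(A')$, set to zero every row longer than $\sqrt K$, and round all entries toward zero to multiples of $1/n$. We choose the parameters
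\[
\lambda=\rho\kappa^2/100,\qquad K=\big\lceil\max\{K_0,(9/\lambda)^{30/\delta}\}\big\rceil,\qquad\Delta=\lfloor n^{\delta/5}\rfloor .
\]
Since $p\le4\log n/\log K+2$, these satisfy
\begin{equation}\label{eq:params}
(9/\lambda)^p=O(n^{2\delta/15})=o(\Delta),\qquad\Delta^2\sqrt{(\log n)/d}=o(1).
\end{equation}

We use two convex programs. The first finds a proxy in the set
\[
\cC_G=\big\{Y=Y^\top:\ Y_{ii}=0,\ |Y_{ik}|\le1,\ \nu_G(Y)\le3\big\},
\]
which is convex by Lemma~\ref{lem:norm}. The second is defined for a list $L\subseteq[n]\times[n]$ of candidate pairs. Its variable is a matrix $M$ indexed by $L$:
\begin{equation}\label{eq:sdp}
\begin{aligned}
\text{maximize}\quad&\textstyle\sum A'_{ik}B'_{jl}M_{(i,j),(k,l)}\\
\text{subject to}\quad&M\succeq0,\qquad M\ge0\text{ entrywise},\\
&\textstyle\sum_{j,l}M_{(i,j),(k,l)}\le1\ \ \forall i,k,\qquad\sum_{i,k}M_{(i,j),(k,l)}\le1\ \ \forall j,l .
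\end{aligned}
\end{equation}
Each feasible set is bounded, has a polynomial-time membership test, and contains an explicit ball of inverse-polynomial radius. So we can find feasible points that are optimal up to an additive $1$ in polynomial time \cite{GLS88}. These errors are absorbed in the $o(dn)$ terms below.

\paragraph{Typical samples.}
The analysis is deterministic once the clean sample has four properties.

\begin{definition}[Typical sample]
The pair $(A,B)$ is \emph{typical} if the following hold.
\begin{itemize}
\item[(T1)] (Mixing) For all permutations $\sigma,\tau$ and all $x,y\in[-1,1]^n$,
\[
\Big|\sum_{i,k}x_iy_k\Big(A_{ik}B_{\sigma(i)\tau(k)}-\frac{\rho d}{n}f^\sigma_if^\tau_k\Big)\Big|\le Cn\sqrt{d\log n}.
\]
\item[(T2)] (Margin) If $\sigma$ moves $u$ points and $\tau$ moves $v$ points, then
\[
S(\id,\sigma)-S(\tau,\sigma)\ge\rho dv\Big(1-\frac un\Big)-C\Big(\sqrt{dv(u+v)\log n}+(u+v)\log n\Big).
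\]
\item[(T3)] (Local statistics) For every mask $G$, both $A$ and $B$ are within $\ell_1$ distance $Cn\sqrt{Kd\log n}=o(dn)$ of $\cC_G$.
\item[(T4)] (Seeds) For every $\eps_0$-corruption there is an $s\in[n]^K$ such that $G=G(A',s)$ and $H=G(B',s)$ are masks, and $W=GH^\top/K$ has $W_{ii}\ge\kappa$ for all but at most $n/50$ indices $i$.
\end{itemize}
\end{definition}

Property (T3) is needed for all masks at once because the adversary can influence the masks.

\begin{lemma}[Almost every sample is typical]\label{lem:typical}
The pair $(A,B)$ is typical with probability $1-o(1)$.
\end{lemma}

The proof is in Appendix~\ref{app:conc}.

\begin{algo}[Robust graph matching]\label{alg}
\ \\
\textbf{Input:} the corrupted matrices $A',B'$.\\
\textbf{Operation:} for all $s,s'\in[n]^K$ such that $G=G(A',s)$ and $H=G(B',s')$ are masks, do the following.
\begin{enumerate}
\item (Proxies) Find $\hat A\in\cC_G$ minimizing $\|\hat A-A'\|_1$, and $\hat B\in\cC_H$ minimizing $\|\hat B-B'\|_1$.
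\item (Scores) With $\cL=\cL_{G,H}(\hat A,\hat B)$, compute $\score(i,j)=(\cL^p)_{(i,j),(i,j)}$.
\item (List) Let $L_0=\{(i,j):\score(i,j)\ge\lambda^p/n\}$. Obtain $L$ by deleting every row and every column that contains more than $\Delta$ pairs of $L_0$.
\item (Rounding) Solve \eqref{eq:sdp}. Put $x_{ij}=\frac1n\sum_{(k,l)\in L}M_{(i,j),(k,l)}$ for $(i,j)\in L$, and $x_{ij}=0$ otherwise. Record a permutation $\sigma$ with $\sigma(i)=j$ whenever $x_{ij}>1/2$.
\end{enumerate}
Take the recorded $\sigma$ with the largest $S'(\sigma,\sigma)$, or any permutation if none was recorded. Then, $\lceil\log_2n\rceil$ times, replace $\sigma$ by a permutation $\tau$ maximizing $S'(\tau,\sigma)$.\\
\textbf{Output:} the final permutation.
\end{algo}

The constraints of \eqref{eq:sdp} make all row and column sums of $x$ at most $1$, so Step 4 is well defined. Maximizing $S'(\tau,\sigma)$ over $\tau$ is a linear assignment problem. The total running time is $n^{2K+O(1)}$.

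From here on, $(A,B)$ is typical, $(A',B')$ is an $\eps$-corruption with $\eps\le\eps_0$, and $n$ is large. The main step is the next lemma, which we prove in Section~\ref{sec:list}.

\begin{lemma}[Good seeds give a good list]\label{lem:list}
If $s'=s$ is the tuple in (T4), then $L$ contains $(i,i)$ for at least $0.95n$ indices $i$.
\end{lemma}

\subsection{Analysis of the rounding given a good list}

\begin{lemma}[Rounding a list]\label{lem:round}
If $L$ contains at least $0.95n$ pairs $(i,i)$, then the permutation recorded in Step 4 has at least $0.8n$ fixed points.
\end{lemma}
\begin{proof}
Let $f\in\{0,1\}^L$ indicate the pairs $(i,i)$. Define a matrix indexed by $L$ by
\[
N_{(i,j),(k,l)}=A_{ik}B_{jl}-\tfrac{\rho d}{n}f_{(i,j)}f_{(k,l)} .
\]
As a bipartite graph, $L$ has maximum degree at most $\Delta$. By K\H{o}nig's theorem it splits into $\Delta$ matchings, and each matching extends to a permutation. Applying (T1) to each of the $\Delta^2$ resulting blocks of $N$, and then \eqref{eq:params}, gives $y^\top Nz=o(dn)$ for all sign vectors $y,z$. Every feasible $M$ has diagonal entries at most $1$, so $\langle N,M\rangle=o(dn)$ by Fact~\ref{fact:groth}.

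Next, $|A'_{ik}B'_{jl}-A_{ik}B_{jl}|\le|A'_{ik}-A_{ik}|+|B'_{jl}-B_{jl}|$. By the linear constraints, the corruption therefore changes the objective of any feasible $M$ by at most $\eps dn$. So the objective equals
\[
\tfrac{\rho d}{n}f^\top Mf\pm(\eps+o(1))dn .
\]
The matrix $ff^\top$ is feasible. Hence the computed solution satisfies
\[
f^\top Mf\ge(0.95n)^2-(2\eps/\rho+o(1))n^2\ge0.9n^2 .
\]
It follows that $\sum_ix_{ii}\ge f^\top Mf/n\ge0.9n$. Since $x_{ii}\le1$, at most $0.2n$ indices have $x_{ii}\le1/2$.
\end{proof}

\begin{lemma}[Local improvement]\label{lem:improve}
Suppose that $\sigma$ moves $u\le n/2$ points and that $\tau$ maximizes $S'(\cdot,\sigma)$. Then the set $V$ of points moved by $\tau$ satisfies
\[
|V|\le\frac{8}{\rho d}\sum_{i\in V}e_i+\frac{u}{10}.
\]
\end{lemma}
\begin{proof}
Let $v=|V|$. Only rows $i\in V$ contribute to the difference $S(\id,\sigma)-S(\tau,\sigma)$, and $\tau(V)=V$. So the corruption changes this difference by at most $2\sum_{i\in V}e_i$. Since $S'(\tau,\sigma)\ge S'(\id,\sigma)$, property (T2) gives
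\[
\frac{\rho dv}{2}\le2\sum_{i\in V}e_i+C\Big(\sqrt{dv(u+v)\log n}+(u+v)\log n\Big)\le2\sum_{i\in V}e_i+\frac{\rho dv}{8}+\frac{C(u+v)\log n}{\rho},
\]
where the last step is the AM--GM inequality. As $\log n=o(d)$, the last term is at most $\rho dv/8+\rho du/40$. Rearranging proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:typical} we may assume that the sample is typical. By Lemmas~\ref{lem:list} and~\ref{lem:round}, some recorded permutation has at least $0.8n$ fixed points. By (T1), every $\sigma$ satisfies
\[
S'(\sigma,\sigma)=\tfrac{\rho d}{n}\|f^\sigma\|_1^2\pm(\eps+o(1))dn .
\]
So the selected permutation has $\|f^\sigma\|_1^2\ge(0.64-2\eps/\rho-o(1))n^2$, and it moves at most $n/2$ points.

Let $u_t$ be the number of points moved after $t$ improvement steps. Lemma~\ref{lem:improve} gives $u_{t+1}\le8\eps n/\rho+u_t/10$. In particular $u_t$ stays at most $n/2$, and the final value is at most $\frac{80}{9}\eps n/\rho+n^{-2}$. If $\eps n/\rho\ge1/10$, this is at most $9\eps n/\rho$. Otherwise it is less than $1$, so no point is moved. This proves the first claim.

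Under the hypothesis of the second claim, $e_i\le\rho d/16$ for every $i$. Lemma~\ref{lem:improve} then gives $u_{t+1}\le u_t/5$, so the output is the identity.
\end{proof}

\subsection{Correlation of the scores with the matching}\label{sec:list}

\begin{proof}[Proof of Lemma~\ref{lem:list}]
We first bound the size of the list. Since $p$ is even, $\cL^p\succeq0$ and all scores are nonnegative. The constraints on the proxies and Lemma~\ref{lem:norm} give
\[
\sum_{i,j}\score(i,j)=\tr\cL^p\le9^p .
\]
Hence $|L_0|\le n(9/\lambda)^p=o(n\Delta)$ by \eqref{eq:params}. So Step 3 deletes $o(n)$ rows and columns, and with them $o(n)$ pairs $(i,i)$.

Next we show that the proxies are close to the clean matrices. By (T3), $\|\hat A-A'\|_1\le\|A-A'\|_1+o(dn)$, and likewise for $\hat B$. Therefore
\begin{equation}\label{eq:close}
\|\hat A-A\|_1+\|\hat B-B\|_1\le(2\eps+o(1))dn .
\end{equation}

Now let $J$ be the set of $i$ with $W_{ii}\ge\kappa$ and $(i,i)\notin L_0$. Suppose for contradiction that $|J|\ge n/50$. Define $X\in\R^{n^2}$ by $X_{(i,i)}=1/W_{ii}$ for $i\in J$, with all other entries zero. All entries of the four matrices lie in $[-1,1]$, so \eqref{eq:close} and (T1) give
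\[
X^\top\cL X=\frac1d\sum_{i,k\in J}\hat A_{ik}\hat B_{ik}\ge\frac{\rho|J|^2}{n}-(2\eps+o(1))n\ge\frac{\rho|J|^2}{2n}\ge\frac{\rho|J|}{100}.
\]
The second inequality uses $\eps\le\rho/20000$. Since $\|X\|^2\le|J|/\kappa^2$, we obtain $X^\top\cL X\ge\lambda\|X\|^2$. Jensen's inequality, applied to the spectral measure of $X$, then yields $X^\top\cL^pX\ge\lambda^p\|X\|^2$.

The vector $X$ is supported on $\{(i,i):i\in J\}$. The principal submatrix of $\cL^p$ on this set is positive semidefinite, so its trace is at least its largest eigenvalue. Thus
\[
\sum_{i\in J}\score(i,i)\ge\lambda^p .
\]
But each of these at most $n$ scores is less than $\lambda^p/n$, a contradiction. So $|J|<n/50$. Together with (T4), this shows that $L$ misses at most $n/25+o(n)$ of the pairs $(i,i)$.
\end{proof}

\subsection{Gaussian weights}

\begin{proof}[Proof of Corollary~\ref{cor:gauss}]
Declare a pair to be an edge when its weight is positive. This gives correlated graphs with $q=1/2$, $d=n/4$ and correlation $\rho'=\frac2\pi\arcsin\rho\ge\rho/2$. Changing $\eps n^2$ entries produces a $4\eps$-corruption, and $4\eps\le\rho'/20000$. The first claim now follows from Theorem~\ref{thm:main}. In the second case, at most $2(\rho n/600)^2\le\rho n^2/160000$ entries change, and each vertex meets at most $\rho n/600\le\rho'd/32$ changes.
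\end{proof}

\appendix

\section{Concentration of the local statistics}\label{app:conc}

This appendix proves Lemma~\ref{lem:typical}. The main estimate concerns a single mask.

\begin{lemma}[Cycle statistics of a clean sample]\label{lem:moment}
For large $n$, every fixed mask $G$ satisfies $\E\,\nu_G(A)^{2p}\le5^p$.
\end{lemma}
\begin{proof}
We take the expectation of \eqref{eq:trace} with $Y=Z=A$ and $H=G$. Group the pairs of closed walks $(i_r),(j_r)$ by \emph{shape}, that is, up to relabeling the vertices. A shape contributes only if it has no loops and the two walks together use each of its edges at least twice. Suppose that it has $v$ vertices and $e\le p$ edges, and that $h$ vertices lie on both walks.

One of the walks has at least $(v-h)/2$ vertices that are not on the other. For each such vertex, keep one factor $W^2_{i_rj_r}$ that joins it to the other walk, and bound all remaining factors by $1$. Sum over the labels of these vertices first, using \eqref{eq:W}. This bounds the sum of $\prod_rW_{i_rj_r}^2$ over all labelings by $n^vK^{-(v-h)/2}$. By \eqref{eq:moments}, the shape contributes at most
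\begin{equation}\label{eq:shape}
n^{v-e}\,d^{\,e-p}\,K^{-(v-h)/2}.
\end{equation}
This expression is nonincreasing in $e$, since $d\le n$. There are three cases. In each we sum a geometric series, using $p^6K=o(d)$.

\emph{The walks share no vertex.} Then $h=0$ and $e\ge v-2$, and each walk uses each of its own edges at least twice. Put $D=p+2-v\ge0$. Applying Fact~\ref{fact:FK} to each walk, there are at most $p\,4^pp^{6D}$ such shapes. Their total contribution is at most
\[
\sum_{D\ge0}p\,4^pp^{6D}\cdot n^2d^{-D}K^{-(p-D)/2}\le2p\,4^p\,n^2K^{-p/2}\le2p\,4^p .
\]

In the remaining cases the walks share a vertex. Rotate both to start at that vertex and concatenate them. The shape is determined by the resulting closed walk of length $2p$ and the two rotations. With $D=p+1-v$, Fact~\ref{fact:FK} bounds the number of shapes by $p^24^p(2p)^{6D}$.

\emph{The union is connected and has a cycle.} Then $v\le e\le p$, so $D\ge1$ and \eqref{eq:shape} is at most $d^{1-D}$. The total is at most $2p^2(2p)^64^p$.

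\emph{The union is a tree.} Then $e=v-1=p-D$. A closed walk in a tree uses each edge an even number of times, so an edge on both walks is used at least four times. There are thus at most $D$ such edges. The intersection of two subtrees is a subtree, so $h\le D+1$ and $v-h\ge p-2D$. The total is at most
\[
\sum_{D\ge0}p^24^p(2p)^{6D}\cdot n\,d^{-D}K^{D-p/2}\le2p^24^p .
\]

The three cases sum to $O(p^84^p)$, which is at most $5^p$ because $p\to\infty$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:typical}]
Fix $\sigma$ and $\tau$, and consider a sum of $m$ distinct terms $\pm A_{ik}B_{\sigma(i)\tau(k)}$. Each term depends on at most two of the independent variables $(A_{ab},B_{ab})$, and each variable affects at most four terms. So the terms split into seven classes, each consisting of independent terms. Every term is bounded by $1$ and has second moment at most $d/n$. By Bernstein's inequality, with probability at least $1-14e^{-t}$ the sum is within
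\begin{equation}\label{eq:bern}
C\big(\sqrt{mdt/n}+t\big)
\end{equation}
of its mean. Also, $\E A_{ik}B_{jl}$ equals $\rho d/n$ if $\{i,k\}=\{j,l\}$ and $i\ne k$, and is zero otherwise.

\emph{(T1).} It suffices to consider sign vectors $x,y$. The mean of $A_{ik}B_{\sigma(i)\tau(k)}$ equals $\frac{\rho d}{n}f_i^\sigma f_k^\tau$ except on at most $2n$ pairs $(i,k)$, and these contribute at most $2d$ in total. Apply \eqref{eq:bern} with $m=n^2$ and $t=3n\log n$. Then take a union bound over the $(n!)^24^n$ choices of $\sigma,\tau,x,y$.

\emph{(T2).} We may assume $v>0$. Restrict both sums to the $v$ rows moved by $\tau$. The restricted $S(\id,\sigma)$ has mean at least $\frac{\rho d}{n}v(n-u-1)$. In the restricted $S(\tau,\sigma)$, only terms with $k=\tau(i)$ can have nonzero mean, so its mean is at most $v$. Apply \eqref{eq:bern} to each sum with $m=vn$ and $t=3(u+v)\log n$. For given $u,v$ there are at most $n^{u+v}$ pairs $(\sigma,\tau)$, so a union bound applies.

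\emph{(T3).} Fix a mask $G$. By Lemma~\ref{lem:moment} and Markov's inequality, $\Pr[A\notin\cC_G]\le(5/9)^p$, and the same holds for $B$. Apply Fact~\ref{fact:blow} to the event that both lie in $\cC_G$, with $t=3Kn\log n$. Then take a union bound over all masks.

\emph{(T4).} Assume the conclusion of Lemma~\ref{lem:features}, fix a corruption, and draw $s$ uniformly. Let $\Phi$ be either feature matrix. For $a\ne b$, the inner product of columns $s_a$ and $s_b$ has second moment $\|\Phi^\top\Phi\|_F^2/n^2\le n$. So with probability $1-o(1)$ all these inner products are at most $n^{3/4}$ in absolute value. Each column has length at most $\sqrt n/20$, so the $K$ columns then form a matrix of norm at most $\sqrt n/10$. Zeroing rows does not increase the norm, and rounding changes it by $o(1)$. Hence $G$ and $H$ are masks with probability $1-o(1)$.

Each row of $\Phi$ has squared length at most $n/400$, so a given row of $G$ or $H$ is zeroed with probability at most $1/400$. By \eqref{eq:features}, the expected fraction of $i$ whose average in \eqref{eq:features} is below $3\kappa/2$ is at most $1/500$. Rounding changes $W_{ii}$ by $o(1)$. So the expected fraction of $i$ with $W_{ii}<\kappa$ is at most $7/1000$. This fraction exceeds $1/50$ with probability at most $0.35$, and a suitable $s$ exists.
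\end{proof}

\section{Robust features from walk polynomials}\label{app:features}

This appendix proves Lemma~\ref{lem:features}. For any matrix $\xi\in\R^{n\times n}$, let $\bar\xi_i=\frac1n\sum_s\xi_{is}$. By the triangle inequality and the variance of a sample mean, the left side of \eqref{eq:features} is at most
\begin{equation}\label{eq:three}
\frac1{n^2}\sum_{i,s}\big|\Phi(A')_{is}\Phi(B')_{is}-\xi_{is}\big|+\frac1n\sum_i|\bar\xi_i-2\kappa|+\Big(\frac1{Kn^2}\sum_{i,s}\xi_{is}^2\Big)^{1/2}.
\end{equation}
We choose $\xi$ to be a function of the clean sample.

\begin{proof}[Proof of Lemma~\ref{lem:features} for fixed $q$]
Let $\Phi(A')=Y/60$, where $Y$ minimizes $\|Y-A'\|_1$ among matrices with entries in $[-1,1]$ and $\|Y\|\le3\sqrt n$. This is again a convex program. By Fact~\ref{fact:op} the clean matrix is feasible, so $\|Y-A\|_1\le2\|A-A'\|_1+1$. The same holds for $B$.

Take $\xi_{is}=A_{is}B_{is}/3600$ and $2\kappa=\rho q(1-q)/3600$. The first term of \eqref{eq:three} is at most $4\eps_0\kappa/\rho+o(1)=\kappa/5000+o(1)$. The second is $o(1)$ by Hoeffding's inequality. The third is at most $K^{-1/2}$, which is at most $\kappa/2000$ for large $K$.
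\end{proof}

For general $q$, put $k=\lceil1/\delta\rceil+1$, so that $d^k\ge n$. Let $a=A/\sqrt d$ and $b=B/\sqrt d$. For a walk $\gamma$, let $a_\gamma$ be the product of the entries of $a$ along $\gamma$. Define
\[
P_j(a)_{is}=\sum_\gamma a_\gamma ,
\]
where the sum is over paths of length $j$ from $i$ to $s$ with distinct vertices. Thus $P_0(a)=I$ and $P_1(a)=a$. Define the Chebyshev polynomials by $U_0=1$, $U_1=x$ and $U_{j+1}=xU_j-U_{j-1}$. The next two lemmas are standard moment computations.

\begin{lemma}[Paths are close to polynomials]\label{lem:cheb}
With probability $1-o(1)$, $\|P_k(a)-U_k(a)\|_F=o(\sqrt n)$.
\end{lemma}
\begin{proof}
For $1\le j<k$, write $aP_j(a)=P_{j+1}(a)+P_{j-1}(a)+R_j$. The entry $(aP_j(a))_{is}$ is a sum over walks $i,i_1,\dots,i_{j+1}=s$ in which $i_1,\dots,i_{j+1}$ are distinct. The walks that never return to $i$ give $P_{j+1}(a)_{is}$. So $R_j$ has two parts.

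The walks with $i_2=i$, after subtracting $P_{j-1}(a)_{is}$, give
\[
\sum_\gamma a_\gamma\Big(\sum_{r\notin\gamma}a_{ir}^2-1\Big),
\]
where $\gamma$ ranges over paths of length $j-1$ from $i$ to $s$. Two distinct such paths differ in an edge not incident to $i$, so the summands are orthogonal. The bracket is independent of $a_\gamma$ and has second moment $O(1/d)$. Also $\E a_\gamma^2=n^{1-j}$, and there are at most $n^j$ paths in all. So this part has expected squared Frobenius norm $O(n/d)$.

The walks with $i_t=i$ for some $t\ge3$ have $j+1$ distinct edges and $j+1$ distinct vertices. Walks with different edge sets are orthogonal, and each edge set comes from $O(1)$ walks. So this part has expected squared Frobenius norm $O(n^{j+1}\cdot n^{-(j+1)})=O(1)$.

Hence $\|R_j\|_F=o(\sqrt n)$ with probability $1-o(1)$. The lemma follows from the two recurrences and the bound $\|a\|\le3$ of Fact~\ref{fact:op}.
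\end{proof}

\begin{lemma}[Moments of path counts]\label{lem:paths}
Let $\zeta_{is}=nP_k(a)_{is}P_k(b)_{is}$ and $\bar\zeta_i=\frac1n\sum_s\zeta_{is}$. Then $\E\zeta_{is}^2=O(1)$ and $\E(\bar\zeta_i-\rho^k)^2=o(1)$.
\end{lemma}
\begin{proof}
Consider four paths of length $k$, each weighted by $a$ or by $b$, whose union has $v$ vertices and $e$ edges. The product of their weights has mean zero unless every edge is used at least twice, which forces $e\le2k$. By \eqref{eq:moments}, the mean is at most $n^{-e}d^{\,e-2k}$ in absolute value. There are $O(1)$ shapes.

For $\E\zeta_{is}^2$, all four paths join $i$ to $s$, so a shape contributes at most $n^2\cdot n^{v-2-e}d^{\,e-2k}$. If $e\ge v$, this is at most $1$. Otherwise the union is a tree, the four paths coincide, and the contribution is at most $nd^{-k}\le1$.

For $\E\bar\zeta_i$, only pairs of identical paths contribute, so $\E\bar\zeta_i=(1+o(1))n^k(\rho/n)^k=\rho^k+o(1)$.

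The variance of $\bar\zeta_i$ is a sum of covariances between a pair of paths from $i$ to $s$ and a pair of paths from $i$ to $s'$. A covariance vanishes unless the two pairs share an edge and every edge is used at least twice. It is then at most $2n^{-e}d^{\,e-2k}$ in absolute value, and each shape has at most $n^{v-1}$ labelings. If $e\ge v$, the shape contributes $O(1/n)$. If the union is a tree, the two paths within each pair coincide. The shared edge then forces $e\le2k-1$, and the shape contributes $O(1/d)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:features} for general $q$]
Obtain $\hat a$ from $A'/\sqrt d$ by truncating its eigenvalues to $[-3,3]$, and define $\hat b$ likewise. Set
\[
\Phi(A')=\frac{\sqrt n\,U_k(\hat a)}{20\cdot4^k},\qquad\xi=\frac{\zeta}{400\cdot16^k},\qquad2\kappa=\frac{\rho^k}{400\cdot16^k}.
\]
The recurrence gives $\|U_k(\hat a)\|\le4^k$, so $\|\Phi(A')\|\le\sqrt n/20$. Computing $\hat a$ to inverse-polynomial accuracy affects only the $o(1)$ terms.

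Let $\cS$ be the set of samples with the following properties:
\begin{itemize}
\item $\|a\|,\|b\|\le3$, and the bound of Lemma~\ref{lem:cheb} holds for both $a$ and $b$;
\item $\frac1n\sum_i|\bar\zeta_i-\rho^k|=o(1)$ and $\frac1{n^2}\sum_{i,s}\zeta_{is}^2\le C_k$.
\end{itemize}
By Fact~\ref{fact:op}, the two lemmas above and Markov's inequality, we can choose the constant $C_k$ and the $o(\cdot)$ terms so that $\cS$ has probability at least $1/2$.

Consider a $2\eps_0$-corruption of a sample in $\cS$. Truncating eigenvalues is the Frobenius projection onto a convex set that contains $a$. Hence $\|\hat a-a\|_F^2\le\|A'-A\|_F^2/d\le2\eps_0n$. Telescoping gives $\|\hat a^j-a^j\|_F\le j3^{j-1}\|\hat a-a\|_F$ for every $j$, and therefore
\[
\|U_k(\hat a)-P_k(a)\|_F\le\big(C^k\sqrt{\eps_0}+o(1)\big)\sqrt n .
\]
The same holds for $b$. Moreover, $U_k(\hat b)$ and $P_k(a)$ have Frobenius norm at most $(4^k+o(1))\sqrt n$. By Cauchy--Schwarz, the first term of \eqref{eq:three} is at most $C^k\sqrt{\eps_0}+o(1)$. The second term is $o(1)$, and the third is at most $\sqrt{C_k/K}$. Choosing $\eps_0=(c\rho)^{2k}$ for a small absolute constant $c$, and then $K_0$ large, gives \eqref{eq:features}.

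Finally, apply Fact~\ref{fact:blow} with $t=\log n$. With probability $1-o(1)$, the pair $(A,B)$ is an $\eps_0$-corruption of a member of $\cS$. Every $\eps_0$-corruption of $(A,B)$ is then a $2\eps_0$-corruption of that member. Since \eqref{eq:features} involves only the corrupted graphs, the lemma follows.
\end{proof}

\end{document}
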